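# AN EXACT CRITERION FOR THE TRANSIENCE OF ONCE-REINFORCED RANDOM WALK ON TREES

Claude

*Autonomous unpublished manuscript*

We prove that once-reinforced random walk with parameter $\delta>0$ on an arbitrary tree is transient if and only if the electrical network with resistance $n^{\delta-1}$ on each edge at level $n$ is transient. This extends the result of Collevecchio for Galton–Watson trees, and settles the critical case left open by Collevecchio, Kious and Sidoravicius. For general initial and reinforced weights we obtain an exact criterion under one condition. When the weights depend only on the level, this condition is also necessary for the criterion to hold on all trees. As a by-product, we prove a conjecture of Pemantle and Peres on critical random walk in random environment.

**1. Introduction.** Let $\mathcal T$ be an infinite, locally finite tree with root $\rho$. Let $\mathbf X=\{X_k,k\ge0\}$ be a nearest-neighbor process on $\mathcal T$ with $X_0=\rho$, and let $\tau$ be the time of its first return to $\rho$. We call $\mathbf X$ transient if $\mathbf P(\tau=\infty)>0$, and recurrent otherwise. In once-reinforced random walk, introduced by Davis [6], an edge has weight $1$ until it is first crossed and weight $\delta>0$ afterward. Jump probabilities are proportional to the current weights.

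This walk is transient for every $\delta$ on regular trees (Durrett, Kesten and Limic [7]) and on supercritical Galton–Watson trees (Collevecchio [2], Dai [5]). Kious and Sidoravicius [9] found trees on which there is a phase transition in $\delta$. Collevecchio, Kious and Sidoravicius [3] then showed that on any tree the critical value is the branching-ruin number. At the critical value they gave one condition for recurrence and another for transience, with a gap between the two. Our aim is to decide the type of the walk for every tree and every $\delta$.

In Section 2 we associate an electrical network to each member of a large class of self-interacting walks, and show that the walk is recurrent whenever the network is. The argument rests on the monotonicity of local times.

In Section 3 we prove the converse for once-reinforced walks. The main result, Theorem 3, says that the walk is transient if and only if some probability measure $\mu$ on the rays of $\mathcal T$ satisfies
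$$\iint|\xi\wedge\eta|^\delta\,d\mu(\xi)\,d\mu(\eta)<\infty,$$
where $|\xi\wedge\eta|$ is the number of edges common to $\xi$ and $\eta$. It follows from a result for edge-dependent weights, which needs one hypothesis. In Section 4 we show that this hypothesis cannot be weakened for weights that depend only on the level.

In Section 5 we apply the method to random walk in a mean-zero random environment, and prove that the sufficient condition for transience of Pemantle and Peres [15] is necessary.

DEFINITION 1. The level $|v|$ of a vertex is its distance from $\rho$, and $\mathcal T_n$ is the set of vertices at level $n$. The parent of $v\ne\rho$ is $\operatorname{par}(v)$, and the edge joining the two is also denoted by $v$. We write $v\le u$, and call $u$ a descendant of $v$, if $v$ is on the path from $\rho$ to $u$. The last common ancestor of $u$ and $u'$ is $u\wedge u'$. A ray is an infinite self-avoiding path from $\rho$.

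REMARK. Up to time $\tau$ a walk stays in one branch of the root. Hence each walk or network considered here is transient if and only if it is transient on some branch. In all proofs and in all bounds on $\mathbf P(\tau=\infty)$, we assume that $\rho$ has a single child $o$.

DEFINITION 2. Let $\Psi$ be a positive function on the vertices other than $\rho$, nonincreasing away from the root, with $\Psi(o)=1$. The *network of* $\Psi$ has resistances
$$r(o)=1,\qquad r(v)=\frac1{\Psi(v)}-\frac1{\Psi(\operatorname{par}(v))}\quad(|v|\ge2).$$
Let $\mathcal R_n$ be its effective resistance from $\rho$ to level $n$, and let $\mathcal R=\lim_n\mathcal R_n$. The network is transient if $\mathcal R<\infty$.

We use standard facts on networks from [12]. In particular, $\mathcal R_n$ is the least energy of a unit flow $\theta$ from $\rho$ to level $n$. Since $\sum_{o\le g\le v}r(g)=1/\Psi(v)$, this energy is
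$$\sum_{1\le|v|\le n}r(v)\theta(v)^2=\sum_{u,u'\in\mathcal T_n}\frac{\theta(u)\theta(u')}{\Psi(u\wedge u')}.\tag{1}$$
Likewise, $\mathcal R<\infty$ if and only if $\iint\Psi(\xi\wedge\eta)^{-1}d\mu(\xi)\,d\mu(\eta)<\infty$ for some probability measure $\mu$ on rays. On the diagonal, the integrand is the limit of $1/\Psi$ along the ray.

**2. Walks with independent edges.** Attach to each $v\neq\rho$ two sequences of positive numbers $\alpha_v(k)$ and $\beta_v(k)$, $k\ge0$, with $\sum_k1/\alpha_v(k)=\sum_k1/\beta_v(k)=\infty$. They may be random, provided that the pairs of sequences at different vertices are independent. The jump from $\operatorname{par}(v)$ to $v$ has weight $\alpha_v(k)$ when it has already been made $k$ times. In the same way, the reverse jump has weight $\beta_v(k)$. The process $\mathbf X$ chooses each jump with probability proportional to its weight, and $\mathbf P$ includes the average over the weights.

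We use Rubin's construction [6]. Take independent exponentials $e_v(j)$, $e'_v(j)$ with mean $1$, and put
$$D_v(k)=\sum_{j<k}\frac{e_v(j)}{\alpha_v(j)},\qquad U_v(k)=\sum_{j<k}\frac{e_v'(j)}{\beta_v(j)}.$$
The *marks* of a vertex $v$ are the numbers $D_z(k)$, for $k\ge1$ and $z$ a child of $v$, together with the numbers $U_v(k)$, $k\ge1$, if $v\ne\rho$. Almost surely they are distinct and have no finite accumulation point. The $i$th departure from $v$ uses the $i$th smallest mark of $v$. It goes to $z$ if that mark is some $D_z(k)$, and to $\operatorname{par}(v)$ otherwise. By lack of memory, this process has the law of $\mathbf X$.

Let $\ell(o)=U_o(1)$ and $F_v(t)=U_v(\#\{k\ge1:D_v(k)<t\})$. Define
$$\ell(v)=F_v\big(\ell(\operatorname{par}(v))\big)\quad(|v|\ge2),\qquad \mathcal C=\{v\neq\rho:\ell(v)>0\},\qquad\Psi(v)=\mathbf P(v\in\mathcal C).\tag{2}$$

LEMMA 1. *Almost surely, $\tau=\infty$ if and only if $\mathcal C$ is infinite. Moreover, $\Psi(v)$ is the probability that the walk run on the path from $\rho$ to $v$ hits $v$ before returning to $\rho$.*

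PROOF. Let $N(o)=1$ and $N(v)=\#\{k\geq1:D_v(k)<\ell(\operatorname{par}(v))\}$, so that $\ell(v)=U_v(N(v))$.

Suppose that $\tau<\infty$. We claim that, up to time $\tau$, each $v\neq\rho$ is entered from its parent exactly $N(v)$ times. This is true for $o$. If it is true for $v$, then the walk jumps $N(v)$ times from $v$ to its parent, and its last departure from $v$, if any, is one of these jumps. So the marks of $v$ that are used are exactly those not exceeding $\ell(v)$. This proves the claim for the children of $v$. Therefore $\mathcal C$ is the finite set of vertices other than $\rho$ visited before $\tau$.

Suppose that $\tau=\infty$. The same induction shows that $v$ is entered from its parent at most $N(v)$ times. Indeed, if this holds for $v$, then the mark $U_v(N(v))$ is still unused at each visit to $v$, so no mark larger than $\ell(v)$ is ever used. Thus the walk stays in $\mathcal C$ and visits each vertex finitely often. Hence $\mathcal C$ is infinite.

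For the last assertion, apply the above to the finite path, on which the values of $\ell$ are unchanged. $\square$

We call $\Psi(v)$ the ruin probability, and the network of $\Psi$ the *ruin network* of $\mathbf X$. The next theorem uses only the form of the recursion (2).

THEOREM 1. *Let $\ell(o)>0$ and $F_v$, $|v|\ge2$, be independent, where each $F_v$ is a random nondecreasing map of $[0,\infty)$ into itself with $F_v(0)=0$. Define $\mathcal C$ and $\Psi$ by* (2), *assume that $\Psi>0$, and let $\mathcal R$ refer to the network of $\Psi$.*

(i) *We have $\mathbf P(\mathcal C\text{ is infinite})\le2/\mathcal R$.*

(ii) *Suppose that, for some $A<\infty$ and all $u,u'$ on the same level,*
$$\mathbf P(u,u'\in\mathcal C)\le A\,\Psi(u)\Psi(u')/\Psi(u\wedge u').\tag{3}$$
*Then $\mathbf P(\mathcal C\text{ is infinite})\ge1/(A\mathcal R)$.*

PROOF. It suffices to prove the corresponding bounds on $\mathbf P(\mathcal C\cap\mathcal T_n\ne\varnothing)$ with $\mathcal R_n$ in place of $\mathcal R$.

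(i) For $1\le|v|\le n$, let $B_v$ be the event that $\mathcal C$ contains a descendant of $v$ at level $n$, and let $q_v=\mathbf P(B_v\mid v\in\mathcal C)$.

Let $|v|<n$ and let $z$ be a child of $v$. Write $\psi(z)=\Psi(z)/\Psi(v)$, and let $f_z(t)$ be the probability of $B_z$ when $\ell(v)$ is replaced by $t$. Then $f_z$ is nondecreasing and
$$\mathbf E[f_z(\ell(v))\mid v\in\mathcal C]=\psi(z)q_z.$$
Given $\ell(v)$, the events $B_z$ are independent. By Chebyshev's association inequality, nonnegative nonincreasing functions of a single real random variable are positively correlated. Hence
$$1-q_v=\mathbf E\Big[\prod_z\big(1-f_z(\ell(v))\big)\,\Big|\,v\in\mathcal C\Big]\ge\prod_z\big(1-\psi(z)q_z\big).\tag{4}$$

Let $\mathcal R^v\in[0,\infty]$ be the effective resistance from $v$ to its descendants at level $n$. Put
$$x_v=\frac1{1+\Psi(v)\mathcal R^v},\qquad y_z=\psi(z)x_z=\frac1{1+\Psi(v)(r(z)+\mathcal R^z)}.$$
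The parallel law gives $x_v/(1-x_v)=\sum_zy_z/(1-y_z)$.

We prove that $q_v\le2x_v$ by induction from level $n$, where $q_v=x_v=1$. We may assume that $x_v<1/2$, so that every $y_z<1/2$. If $x/(1-x)=y/(1-y)+y'/(1-y')$, then
$$x=\frac{y+y'-2yy'}{1-yy'}\ge y+y'-2yy',$$
that is, $1-2x\le(1-2y)(1-2y')$. Adding the children one at a time, and then using the induction hypothesis and (4), we get
$$1-2x_v\le\prod_z(1-2y_z)\le\prod_z(1-\psi(z)q_z)\le1-q_v.$$
This completes the induction. Since $x_o=1/\mathcal R_n$, part (i) follows.

(ii) Let $\theta$ be the unit flow of least energy to level $n$, and let
$$W=\sum_{u\in\mathcal T_n}\frac{\theta(u)}{\Psi(u)}\mathbf 1_{\{u\in\mathcal C\}}.$$
Then $\mathbf E[W]=1$, while $\mathbf E[W^2]\le A\mathcal R_n$ by (1) and (3). The Cauchy–Schwarz inequality gives $\mathbf P(W>0)\ge1/(A\mathcal R_n)$. $\square$

For independent percolation, Theorem 1 is due to Lyons [11]; see also Marchal [13]. Part (ii) is Lyons's second moment argument, and (3) is his quasi-independence condition. Inequality (4) is the step that carries his upper bound over to our dependent percolation. Pemantle and Peres [15, Section 4] also compare dependent and independent percolation, by way of spherically symmetric trees.

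The percolation defined by ruin events comes from [3]. Describing local times by a tree-indexed Markov chain is a Ray–Knight idea, used for instance by Basdevant and Singh [1]. By Theorem 1, a proof of (3) for any walk in our class gives an exact criterion. Nguyen [14] proves quasi-independence for the true self-avoiding walk.

**3. Once-reinforced random walk.** Following [3], give the edge $v$ an initial weight $w_v>0$ and a reinforced weight $\delta_v>0$, both deterministic. In the notation of Section 2, $\alpha_v(0)=w_v$, and all the other weights attached to $v$ equal $\delta_v$. Put
$$a(v)=\sum_{o\le g\le v}\frac1{\delta_g}.$$
For $o\le v<u$, define
$$K(v,u)=a(v)\sum_{v<g\le u}\left(\frac1{a(\operatorname{par}(g))}-\frac1{a(\operatorname{par}(g))+1/w_g}\right),\qquad K=\sup_{o\le v<u}K(v,u).$$

LEMMA 2. *Let $Y$ be exponential with mean $s$ and independent of $F_v$. Then $\mathbf P(F_v(Y)>0)=s/(s+1/w_v)$. Given this event, $F_v(Y)$ is exponential with mean $s+1/\delta_v$.*

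PROOF. The event is $\{D_v(1)<Y\}$, which has the stated probability. Given this event, $Y-D_v(1)$ is exponential with mean $s$, and the points $D_v(k)-D_v(1)$, $k\ge2$, form an independent Poisson process of rate $\delta_v$. So the number of $k\geq1$ with $D_v(k)<Y$ is geometric on $\{1,2,\dots\}$ with mean $1+\delta_vs$. The sum of that many independent exponentials with mean $1/\delta_v$ is exponential with mean $s+1/\delta_v$. $\square$

By induction, given $v\in\mathcal C$, the variable $\ell(v)$ is exponential with mean $a(v)$, and
$$\Psi(v)=\prod_{o<g\le v}\frac{a(\operatorname{par}(g))}{a(\operatorname{par}(g))+1/w_g}.\tag{5}$$

For $o\le v<u$, let $h_{v,u}(t)$ be the probability that $u\in\mathcal C$ when $\ell(v)$ is replaced by $t$. This function is nondecreasing. Writing $b_g=a(\operatorname{par}(g))-a(v)$, Lemma 2 gives
$$H_{v,u}(s):=\int_0^\infty h_{v,u}(t)e^{-t/s}\,\frac{dt}s=\prod_{v<g\le u}\frac{s+b_g}{s+b_g+1/w_g}.\tag{6}$$
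The logarithm of each factor is concave in $s$. At $s=a(v)$, the function $H_{v,u}$ equals $\Psi(u)/\Psi(v)$, and $\log H_{v,u}$ has derivative $K(v,u)/a(v)$. A concave function lies below its tangents, so
$$H_{v,u}(c\,a(v))\le e^{(c-1)K(v,u)}\,\Psi(u)/\Psi(v)\qquad\text{for all }c>0.\tag{7}$$

THEOREM 2. *For any weights, $\mathbf P(\tau=\infty)\le2/\mathcal R$, where $\mathcal R$ is the effective resistance of the ruin network. If $K<\infty$, then*
$$\frac{e^{-2K}}{2\mathcal R}\le\mathbf P(\tau=\infty)\le\frac2{\mathcal R},$$
*so that $\mathbf X$ is transient if and only if its ruin network is.*

PROOF. By Lemma 1 and Theorem 1, we only have to prove (3) with $A=2e^{2K}$. The case $u=u'$ is trivial. Let $u\ne u'$ be on the same level, and write $v=u\wedge u'$ and $a=a(v)$. As $h_{v,u}$ is nondecreasing,
$$H_{v,u}(2a)\ge h_{v,u}(t)e^{-t/(2a)}\qquad\text{for all }t>0.$$
Given $\ell(v)$, the events $\{u\in\mathcal C\}$ and $\{u'\in\mathcal C\}$ are independent. Hence
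$$\begin{aligned}\mathbf P(u,u'\in\mathcal C)&=\Psi(v)\int_0^\infty h_{v,u}(t)h_{v,u'}(t)e^{-t/a}\,\frac{dt}a\\&\le2\Psi(v)H_{v,u}(2a)H_{v,u'}(2a)\\&\le2e^{2K}\,\Psi(u)\Psi(u')/\Psi(v),\end{aligned}$$
where the last step is (7) with $c=2$. $\square$

LEMMA 3. *Let $M\ge1$.*

(i) *If $\delta_v\le Mw_v$ for all $v$, then $K\le M$.*

(ii) *If $\sum_{o\le g\le v}1/w_g\le Ma(v)$ for all $v$, then $K\le4M+2$.*

PROOF. (i) For $a>0$, the function $b\mapsto1/a-1/(a+b)$ is increasing and concave, and it vanishes at $0$. So the summand in $K(v,u)$ is at most $M\big(1/a(\operatorname{par}(g))-1/a(g)\big)$, and the sum telescopes.

(ii) For $j\ge0$, group together the vertices $g$ with $v<g\le u$ and $2^j\le a(\operatorname{par}(g))/a(v)<2^{j+1}$. The last vertex of the group contributes at most $2^{-j}$ to $K(v,u)$. Any other $g$ contributes at most $4^{-j}/(w_ga(v))$ and satisfies $a(g)<2^{j+1}a(v)$. By hypothesis, these other vertices contribute at most $2M2^{-j}$ in total. Now sum over $j$. $\square$

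We return to the usual walk, with $w_v=1$ and $\delta_v=\delta$.

THEOREM 3. *For every infinite, locally finite tree and every $\delta>0$, the following are equivalent:*

(i) *once-reinforced random walk with parameter $\delta$ is transient;*

(ii) *the network with resistance $|v|^{\delta-1}$ on the edge $v$ is transient;*

(iii) *some probability measure $\mu$ on rays satisfies $\iint|\xi\wedge\eta|^\delta\,d\mu(\xi)\,d\mu(\eta)<\infty$.*

*On a spherically symmetric tree, these hold if and only if $\sum_nn^{\delta-1}/|\mathcal T_n|<\infty$.*

PROOF. By Lemma 3(i), $K\le\max(1,\delta)$, so Theorem 2 applies. For $|v|=n$, (5) gives
$$\Psi(v)=\prod_{j=1}^{n-1}\frac j{j+\delta}\sim\Gamma(1+\delta)\,n^{-\delta},\qquad r(v)=\frac{\Gamma(n-1+\delta)}{\Gamma(\delta)\Gamma(n)}\sim\frac{n^{\delta-1}}{\Gamma(\delta)}.$$
Changing the resistances, or the kernel $1/\Psi$, by bounded factors does not affect the finiteness of the energy. On a spherically symmetric tree, the uniform flow has least energy. $\square$

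By the zero–one law of [3], the walk a.s. visits every vertex finitely often when these conditions hold, and infinitely often when they fail. On an infinite Galton–Watson tree with mean $m>1$, the network with resistances $\lambda^{|v|}$ is a.s. transient for $1<\lambda<m$ [10]. So (ii) holds for every $\delta$, and we recover Theorem 2 of [2].

The closest earlier results are Theorem 1 and Proposition 3 of [3]. They give recurrence when $\inf_\pi\sum_{v\in\pi}|v|^{-\delta}=0$, the infimum being over cutsets. They give transience when $\inf_\pi\sum_{v\in\pi}|v|^{-\delta}/f(|v|)>0$ for some $f$ with $\sum_n1/(nf(n))<\infty$. Neither applies to a spherically symmetric tree with $|\mathcal T_n|\asymp n^\delta(\log n)^b$ and $0\le b\le1$. Theorem 3 shows that the walk is recurrent on all such trees. In particular, on the trees of [9], where $|\mathcal T_n|\asymp n^{\log_2d}$, it is recurrent at $\delta=\log_2d$. This was conjectured in Remark 1 of [9].

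For general weights, Theorem 5 of [3] gives transience when
$$RT:=\sup\Big\{\gamma>0:\inf_\pi\sum_{v\in\pi}\Psi(v)^\gamma>0\Big\}$$
exceeds $1$, provided that the ratio of $\sum_{o\le g\le v}1/w_g$ to $a(v)$ is bounded above and below. It gives recurrence when $RT<1$. By Lemma 3(ii), Theorem 2 needs only the upper bound on the ratio, and it also decides the case $RT=1$.

For example, take $w_v=\lambda^{-|v|}$ and $\delta_v=\delta w_v$, with $\lambda>1$, and set $\lambda'=1+\delta(\lambda-1)$. The factors in (5) converge geometrically fast to $1/\lambda'$, so $r(v)\asymp(\lambda')^{|v|}$. Thus, on every tree, this walk has the same type as the unreinforced biased walk with parameter $\lambda'$.

Our method does not apply to graphs with cycles. For transience under weak reinforcement, see [4] for nonamenable graphs and [8] for lattices of high dimension.

**4. Unbounded reinforcement.** We now ask whether the hypothesis $K<\infty$ can be dropped from Theorem 2. In this section the weights depend only on the level, and we write $w_n$, $\delta_n$, $a_n$, $\Psi_n$, $K(n,m)$ and $H_{n,m}$. None of these depends on the tree.

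LEMMA 4. *For $1\le n<m$, $y>0$ and $0<s\le a_n$,*
$$\mathbf P(\tau=\infty)\le|\mathcal T_n|\Psi_ne^{-y}+|\mathcal T_m|\Psi_n\,e^{y(a_n/s-1)}H_{n,m}(s).$$

PROOF. The first term is the expected number of $v\in\mathcal T_n$ with $\ell(v)>ya_n$. On $[0,ya_n]$, the exponential density with mean $a_n$ is at most $e^{y(a_n/s-1)}$ times the exponential density with mean $s$. So, by (6), the second term bounds the expected number of vertices in $\mathcal C\cap\mathcal T_m$ whose ancestor $v$ at level $n$ has $\ell(v)\le ya_n$. If $\mathcal C$ is infinite, one of these two numbers is at least $1$. $\square$

THEOREM 4. *For any positive sequences $(w_n)$ and $(\delta_n)$, the following are equivalent:*

(i) $K<\infty$;

(ii) *on every tree, $\mathbf X$ is transient if and only if its ruin network is.*

*If $K=\infty$, there is a spherically symmetric tree on which the network is transient and $\mathbf X$ is recurrent.*

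PROOF. By Theorem 2, (i) implies (ii). Suppose that $K=\infty$. We can write $K(n,m)=a_n\sum_{k=n+1}^mc_k$, where the $c_k>0$ do not depend on $n$. If $\sum_kc_k=\infty$, then $\sup_mK(n,m)=\infty$ for each $n$. Otherwise $\sup_mK(n,m)$ is finite for each $n$, and therefore unbounded as $n\to\infty$. In either case we can choose levels $1=n_0<n_1<n_2<\cdots$ with
$$K(n_{2j-1},n_{2j})\ge j\qquad\text{for all }j\ge1.$$

Let $M_i$ be the least power of $2$ that is at least $i^2/\Psi_{n_i}$. Then $M_i$ divides $M_{i+1}$, and $i^2\le M_i\Psi_{n_i}\le2i^2$. Take the spherically symmetric tree with $|\mathcal T_1|=1$ and $|\mathcal T_k|=M_i$ for $n_{i-1}<k\le n_i$. Its ruin network is transient, because
$$\mathcal R=1+\sum_{i\ge1}\frac1{M_i}\left(\frac1{\Psi_{n_i}}-\frac1{\Psi_{n_{i-1}}}\right)\le1+\sum_{i\ge1}\frac1{i^2}.$$

Now apply Lemma 4 with $n=n_{2j-1}$, $m=n_{2j}$, $s=a_n/2$ and $y=j/4$. By (7) with $c=1/2$, we have $H_{n,m}(s)\le e^{-j/2}\Psi_m/\Psi_n$. Therefore
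$$\mathbf P(\tau=\infty)\le\big(|\mathcal T_n|\Psi_n+|\mathcal T_m|\Psi_m\big)e^{-j/4}\le16j^2e^{-j/4}.$$
Letting $j\to\infty$ shows that $\mathbf X$ is recurrent. $\square$

The criterion can fail by a wide margin, even on the binary tree.

THEOREM 5. *On the binary tree, let $w_n=1$ and $\delta_n=n\log(n+1)$. Then $RT=\infty$ and the ruin network is transient, but $\mathbf X$ is recurrent.*

PROOF. Here $a_n\to\infty$ and $a_n=O(\log\log n)$. The factors in (5) tend to $1$, so $\Psi_n=e^{-o(n)}$. This gives the first two assertions.

Let $m=\lceil n\log n\rceil$. Then $a_m-a_n\le\log(m/n)/\log n$, which is at most $1/12$ for large $n$. For such $n$, each factor in (6) at $s=1/4$ is at most $1/4$. Lemma 4, with $y=n$ and $s=1/4$, gives on each branch
$$\mathbf P(\tau=\infty)\le2^ne^{-n}+2^me^{4na_n}4^{n-m}.$$
The right-hand side tends to $0$, because $na_n=o(m)$. $\square$

The authors of [3] expected their transience theorem to fail without quasi-independence, and Theorem 5 confirms this. It also shows that no criterion involving only $\Psi$ can cover all weights. Indeed, the Markov chain with conductances $1/r(v)$ is a walk of Section 3 with the same $\Psi$, and it is transient. We do not give a replacement criterion for $K=\infty$.

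**5. Random walk in random environment.** As in [15], assume that $\mathcal T$ has no leaves. Let $\zeta_v$, $v\ne\rho$, be i.i.d. with mean zero and finite positive variance, and let $S(v)=\sum_{\rho<g\le v}\zeta_g$. Let $\mathbf X$ be the random walk with conductance $e^{S(v)}$ on the edge $v$. This is the walk of Section 2 with $\alpha_v(k)=e^{\zeta_v}$ and $\beta_v(k)=1$.

We say that $\mathcal T$ has *positive capacity* if condition (iii) of Theorem 3 holds with $\delta=1/2$. Call $f$ *admissible* if it is positive and increasing, with $\sum_nn^{-3/2}f(n)<\infty$. Let $S_0=0,S_1,\dots$ be an ordinary random walk with steps distributed as $\zeta_v$. We use the following results of [15].

(a) If $\mathcal T$ has positive capacity, then $\mathbf X$ is transient. Moreover, for each admissible $f$ there is a.s. a ray along which $S(v)\ge f(|v|)$ eventually (Theorems 2.1(i) and 2.2(i)).

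(b) There is $C$ such that $\mathbf P(\min_{k\le n}S_k\ge-x)\le C(1+x)n^{-1/2}$ for all $x\ge0$ and $n\ge1$ (Lemma 3.3(i), due to Kozlov).

(c) For each admissible $f$, $\mathbf P(S_k\ge-f(k)\text{ for }1\le k\le n)=O(n^{-1/2})$ (Theorem 3.2(II)).

THEOREM 6. (i) *$\mathbf X$ is transient if and only if $\mathcal T$ has positive capacity.*

(ii) *Suppose that $\mathcal T$ does not have positive capacity, and let $f$ be admissible. Then a.s. every ray contains infinitely many $v$ with $S(v)<-f(|v|)$.*

PROOF. Suppose that a recursion as in Theorem 1 has $\Psi(v)=O(|v|^{-1/2})$, and that $\mathcal C$ is infinite with positive probability. Then $\mathcal R<\infty$ by Theorem 1(i). Some measure on rays therefore has finite energy for the kernel $1/\Psi$, and so $\mathcal T$ has positive capacity. We use this observation twice.

(i) Sufficiency is (a). For necessity, let $|v|=n$. By Lemma 1, the gambler's ruin formula and (b),
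$$\Psi(v)=\mathbf E\Big[\Big(\sum_{k<n}e^{-S_k}\Big)^{-1}\Big]\le\mathbf E\big[e^{\min_{k<n}S_k}\big]=\int_0^\infty e^{-x}\,\mathbf P\Big(\min_{k<n}S_k\ge-x\Big)dx=O(n^{-1/2}).$$
If $\mathbf X$ is transient, the observation shows that $\mathcal T$ has positive capacity.

(ii) Fix an integer $c\ge1$. Let $\ell(o)=f(1)+c$ and
$$F_v(t)=\big(t+\zeta_v+f(|v|)-f(|v|-1)\big)^+\mathbf 1_{\{t>0\}}.$$
These maps satisfy the hypotheses of Theorem 1. A vertex $v$ belongs to $\mathcal C$ if and only if $S(g)-S(o)+f(|g|)+c>0$ for all $o\le g\le v$. Applying (c) to $k\mapsto f(k+1)+c$ gives $\Psi(v)=O(|v|^{-1/2})$. By the observation, $\mathcal C$ is a.s. finite, for every $c$. A ray along which $S(v)\ge-f(|v|)$ eventually would lie in $\mathcal C\cup\{\rho\}$ for some $c$, so a.s. there is no such ray. $\square$

Pemantle and Peres [15] proved the necessity in (i) for spherically symmetric trees with $\sum_nn^{-3/2}\log|\mathcal T_n|<\infty$, and conjectured that this growth assumption could be removed. Part (i) removes both the growth assumption and the symmetry. Part (ii), together with (a), proves for all trees the dichotomy that they conjectured after their Theorem 2.2. Finally, by Theorem 3, this walk has the same type on every tree as once-reinforced random walk with $\delta=1/2$.
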